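\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Imc}{\operatorname{Im}}
\newcommand{\Rec}{\operatorname{Re}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title[A mobility edge for tensor covariance]{A mobility edge for random tensor
covariance matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

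\begin{document}

\begin{abstract}
  Let $x$ list the square-free monomials of degree $d$ in $n$ independent copies
  of a symmetric random variable with a smooth sub-Gaussian density, and form
  the covariance matrix of $N\asymp\binom nd$ samples of $x$. We prove that its
  eigenvectors undergo a localization transition at rank $\sqrt N$, for every
  degree with $(n\log n)^{1/3}\ll d\ll n$. This range extends far on both sides
  of the critical scale $d\asymp\sqrt n$. Let $k=N^{\kappa+o(1)}$. For
  $\kappa<1/2$ the $k$th principal component is carried by a single sample and,
  if $\kappa>0$, the nearby eigenvalues have Poisson statistics. For
  $1/2\le\kappa<1$ it is spread over $N^{2\kappa-1+o(1)}$ samples. In the bulk
  it is completely delocalized, provided that the eigenvalue exceeds one or that
  features outnumber samples. Quadratic forms in $x$ do not concentrate at any
  polynomial rate. The proof nevertheless reaches the optimal spectral scale, by
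  adding samples along a characteristic and averaging over their lengths.
\end{abstract}

\maketitle

\section{Introduction}

Take independent copies $X_1,\ldots,X_n$ of a centered variable $X$ of variance
one, and collect their square-free monomials of degree $d$ in the vector
\[
  x=\Bigl(\prod_{i\in I}X_i\Bigr)_{|I|=d}\in\R^p,\qquad p=\binom nd.
\]
From $N$ independent samples of $x$, with $p/N\to c\in(0,\infty)$, form
\[
  S=\frac1N\sum_{a=1}^Nx^{(a)}x^{(a)\T}.
\]
Let $E_1\ge E_2\ge\cdots$ be its eigenvalues, and let $\psi_k\in\R^N$ be a unit
eigenvector of the Gram matrix for $E_k$. Thus $\psi_k(a)^2$ is the share of
sample $a$ in the $k$th principal component. For a Wishart matrix, every
principal component is shared among essentially all the samples. Is this still
true when the features have a high degree?

For growing $d$, the literature has concentrated on the global eigenvalue
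distribution. It is the Marchenko--Pastur (MP) law for $d=o(n^{1/3})$ by Bryson,
Vershynin and Zhao~\cite{BVZ}, and for $d=o(\sqrt n)$ by Yaskov~\cite{Yaskov};
see Cheng and Mikulincer~\cite{CM} for dependent base coordinates.
Xie~\cite{Xie} showed that at $d^2/n\to\lambda$ the squared length of $x$
becomes lognormal and the limit is a free compound-Poisson law with unbounded
support. That paper leaves open the growth rate of $E_1$ and asks what happens
beyond the critical scale. A global law gives no information on individual
eigenvalues or on eigenvectors.

We determine the size of the eigenvectors, and find an Anderson transition. For
a smooth symmetric $X$, for $(n\log n)^{1/3}\ll d\ll n$, and for
$k=N^{\kappa+o(1)}$ with $\kappa<1$,
\begin{equation}
  \|\psi_k\|_\infty^2=N^{o(1)}\min\Bigl\{1,\frac N{k^2}\Bigr\},
  \qquad
  \log E_k\sim d\sqrt{\frac{2v(1-\kappa)\log N}{n}},
  \label{eq:intro}
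\end{equation}
where $v=\E X^4-1$. For $\kappa<1/2$ the $k$th principal component is, to
leading order, the $k$th longest sample. Past rank $\sqrt N$ the samples begin to
mix, and the number taking part grows like $k^2/N$. The first formula continues
to hold in the bulk, under the conditions of Theorem~\ref{thm:main}(iv), where
it becomes complete delocalization. The transition is present at the critical
scale, beyond it, and also in a range of degrees where the global law is still
MP.

\subsection{Why the transition is at rank \texorpdfstring{$\sqrt N$}{sqrt N}}

The following heuristic ignores factors $N^{o(1)}$. The diagonal of the Gram
matrix consists of the squared lengths of the samples, and its other entries
have size $N^{-1/2}$. Near rank $k$ the diagonal entries are spaced by $1/k$, so
perturbation theory should converge for $k\ll\sqrt N$. For larger $k$, Fermi's
golden rule broadens each diagonal entry to a width $k/N$, and a window of that
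width contains $k^2/N$ samples.

This is the mechanism of the Rosenzweig--Porter model, a diagonal matrix plus a
small independent Wigner matrix. Its fractal phase was predicted by Kravtsov,
Khaymovich, Cuevas and Amini~\cite{KKCA} and established by von Soosten and
Warzel~\cite{vSW} and Benigni~\cite{Benigni}. Cipolloni, Erd\H{o}s and
Henheik~\cite{CEH} treat more general deformations, with a mobility edge, and a
Wishart variant is studied in the physics literature~\cite{DCSTV}. In the tensor
model no disorder is added by hand. The diagonal and off-diagonal parts come
from the same light-tailed variables, and the $N^2$ entries are functions of
only $Nn=N^{1+o(1)}$ independent ones. Mobility edges have also been proved for
critical Erd\H{o}s--R\'enyi graphs~\cite{ADK} and for L\'evy
matrices~\cite{ABL}.

\subsection{A local law without concentration of quadratic forms}

Delocalization requires control of the resolvent just above the eigenvalue
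spacing. For samples with dependent coordinates, such local laws were proved by
Fan, Ma, Paquette and Wang~\cite{FMPW} and by Ma and Misiakiewicz~\cite{MM}.
Both assume that quadratic forms concentrate at the optimal rate, which is
$N^{-1/2+o(1)}$ for bounded matrices and unit vectors. Tensors violate this even
after normalization. The fraction of $|x|^2$ carried by the monomials containing
$X_1$ has mean $d/n=N^{-o(1)}$, and it vanishes with $X_1$.

We estimate $e^\T(S-z)^{-1}e$ for a fixed vector $e$, using the other samples as
the source of randomness. They are added one at a time while $z$ moves toward
the real axis, in such a way that this quantity is nearly a martingale. The idea
of following a characteristic comes from the Brownian argument of~\cite{vSW}.
The new difficulty is the drift. It involves the quadratic form of the incoming
sample, and in general an error in that form is amplified as $z$ approaches the
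axis.

Averaging over the length of the incoming sample removes the amplification. In
the tail of the spectrum, the averaged drift is almost insensitive to the
quadratic form. In the bulk we set aside a small random subsample, with a length
distribution chosen so that the sensitivity vanishes exactly to first order.
Theorem~\ref{thm:flow} covers both cases. The localized side is perturbative, in
the spirit of the work of Lee and Schnelli on deformed Wigner
matrices~\cite{LS} and of Ding, Xie, Yu and Zhou on the largest eigenvalues of
elliptical models~\cite{DXYZ}.

Section~\ref{sec:radius} contains the estimates for one sample and
Section~\ref{sec:flow} the resolvent argument. Sections~\ref{sec:tail}
and~\ref{sec:bulk} treat the tail and the bulk.

\section{Model and main theorem}
\label{sec:model}

We assume that $X$ is symmetric, has variance one, and has a density $e^{-V}$
with $V\in C^1(\R)$ such that, for some constant $C$,
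\begin{equation}
  |V'(t)|\le C(1+|t|),\qquad \E e^{X^2/C}<\infty.
  \label{eq:base}
\end{equation}
Examples are the standard Gaussian and the normalized sum of a Gaussian and any
independent bounded symmetric variable. As $n\to\infty$, we assume
\begin{equation}
  \frac{d^3}{n\log n}\to\infty,\qquad \frac dn\to0,\qquad
  \frac pN\to c\in(0,\infty).
  \label{eq:regime}
\end{equation}
Put $v=\E X^4-1>0$ and
\[
  \ell=d\sqrt{2v\log N/n}.
\]
Since $d\log(n/d)\le\log p\le d\log(en/d)$, for every constant $C$ we have
\begin{equation}
  nC^d=N^{o(1)},\qquad \log N=o(n),\qquad
  \log\log N+\frac{d^2}n\ll\ell\ll\log N.
  \label{eq:scales}
\end{equation}

Write
\[
  y_a=\frac{x^{(a)}}{\sqrt N},\qquad r_a=|y_a|^2,\qquad u_a=\frac{y_a}{|y_a|},
  \qquad D_a=\frac1{r_a},
\]
and drop the index for a generic sample. Let $r_{(1)}>r_{(2)}>\cdots$ be the
ordered squared lengths, and let $a_k$ be the index of $r_{(k)}$. If $E_k>0$ and
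$\phi_k$ is a corresponding unit eigenvector of $S=\sum_ay_ay_a^\T$, then
$\psi_k(a)=E_k^{-1/2}\langle y_a,\phi_k\rangle$.

\begin{theorem}
  \label{thm:main}
  Assume \eqref{eq:base} and \eqref{eq:regime}. Let $k=k_n\le\min(N,p)$ satisfy
  $\log k/\log N\to\kappa\in[0,1]$, and fix $\eps>0$.
  \begin{enumerate}
    \item[(i)] If $\kappa<1$, then $\ell^{-1}\log E_k\to\sqrt{1-\kappa}$ in
      probability.
    \item[(ii)] If $\kappa<1/2$, then $\psi_k(a_k)^2\to1$ and $E_k/r_{(k)}\to1$
      in probability. If also $\kappa>0$, there are deterministic $\Delta_n>0$
      such that the gaps $(E_{k+j-1}-E_{k+j})/\Delta_n$, $j\ge1$, converge in
      finite-dimensional distributions to independent standard exponential
      variables.
    \item[(iii)] If $1/2\le\kappa<1$, then with probability tending to one
      \[
        \|\psi_k\|_\infty^2\le N^{1-2\kappa+\eps},
      \]
      and there is a set $W$ of at most $N^{2\kappa-1+\eps}$ samples with
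      $\sum_{a\in W}\psi_k(a)^2\ge1-\eps$.
    \item[(iv)] If $\kappa=1$, then with probability tending to one
      \[
        E_k\ge1+\eps\quad\text{implies}\quad\|\psi_k\|_\infty^2\le N^{-1+\eps}.
      \]
      If $c>1$ and $k\le(1-\eps)N$, the condition on $E_k$ is not needed.
  \end{enumerate}
\end{theorem}

An event has \emph{overwhelming probability} if, for every $K$, it fails with
probability at most $N^{-K}$ for large $n$. We write $Y\prec Y'$ if, for every
$\eps>0$, $|Y|\le N^\eps Y'$ with overwhelming probability. The letter $e$
denotes a deterministic real unit vector, and bounds involving it are uniform
in $e$. A bound that holds with overwhelming probability for every sequence of
parameters in a given range holds uniformly in that range, and therefore
simultaneously for polynomially many values.

The next theorem is the resolvent input to parts (iii) and (iv). It makes no
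reference to tensors and assumes nothing about quadratic forms in $u$.

\begin{theorem}[Adding samples of random length]
  \label{thm:flow}
  Let $p\asymp N$, $m\le N$, and fix $\delta\in(0,1)$. Let $(u_j,D_j)$ be
  independent copies of a pair $(u,D)$, with $u$ a unit vector in $\R^p$ and
  $D>0$, and let $A_0$ be an independent real symmetric matrix. Put
  \[
    A=A_0+\sum_{j=1}^mD_j^{-1}u_ju_j^\T,\qquad
    \Phi_u(\xi)=\E\Bigl[\frac1{D+\xi}\,\Big|\,u\Bigr].
  \]
  Let $z,\zeta,\xi_0\in\C_+$ and $\Theta\in[N^{-1},1/2]$ be deterministic, and
  set $\eta=\Imc z$, $\Gamma=\Imc\xi_0$, $\beta=\E\Phi_u(\zeta)$. Suppose that
  $\Imc\zeta\ge N^{-1}$, $\Gamma\le N^{o(1)}$, $p\eta\Gamma\Theta^2\ge N^\delta$,
  and:
  \begin{enumerate}
    \item[(a)] $\E uu^\T=I/p$, $\E[\Phi_u(\zeta)uu^\T]=\beta I/p$, and
      $\langle e,u\rangle^2\prec N^{-1}$;
    \item[(b)] $|\beta|\le N^{o(1)}$ and $-\Imc\beta\ge N^{-o(1)}$;
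    \item[(c)] almost surely, whenever $|\xi-\xi_0|\le\Theta\Gamma$,
      \[
        \E\bigl[|D+\xi|^{-2}\,\big|\,u\bigr]\le N^{o(1)}/\Gamma,\qquad
        |\Phi_u(\xi)-\Phi_u(\zeta)|\le N^{-\delta}\Theta;
      \]
    \item[(d)] for $z_0=z-m\beta/p$, with overwhelming probability
      $|e^\T(A_0-z_0)^{-1}e-\xi_0|\le\Theta\Gamma/4$.
  \end{enumerate}
  Then $|e^\T(A-z)^{-1}e-\xi_0|\le\Theta\Gamma/2$ with overwhelming probability.
\end{theorem}

\begin{remark}
  (i) At the critical scale $d^2/n\to\lambda>0$, the theorem gives
  $\log\|S\|\sim\sqrt{2\lambda v\log N}$, and places the mobility edge at
  $\log E\sim\sqrt{\lambda v\log N}$.

  (ii) For $c>1$ it describes the eigenvectors of all the nonzero eigenvalues
  except the smallest $\eps N$. For $c\le1$ it does not cover eigenvalues below
  $1+\eps$. We do not identify the local eigenvalue statistics in the
  delocalized phases.

  (iii) Our hypotheses on $X$ are stronger than the fourth moment that suffices
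  for the global law in~\cite{Xie}. Some restriction is necessary, since for a
  Rademacher variable all samples have the same length.
\end{remark}

\section{The radius}
\label{sec:radius}

Signed permutations of $\X=(X_1,\ldots,X_n)$ act on $x$ by orthogonal matrices.
Let $\mu$ be the law of $y$. Call a probability law \emph{admissible} if it is
invariant under this action and is at most $N^2\mu$.

\begin{lemma}
  \label{lem:marginals}
  If $y$ has an admissible law, then $\langle e,y\rangle^2\prec N^{-1}$ and
  $r\prec1$. Every matrix commuting with the action is scalar. In particular,
  $\E[h(r)uu^\T]=\E h(r)\,I/p$ for bounded $h$.
\end{lemma}

\begin{proof}
  Let $q\ge2$. Multiply the $X_i$ by independent signs and apply the
  hypercontractive inequality~\cite[Theorem~9.21]{ODonnell} to the signs. With
  Minkowski's inequality this gives, under $\mu$,
  \[
    \|\langle e,x\rangle\|_q
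    \le(q-1)^{d/2}\Bigl\|\sum_Ie_I^2x_I^2\Bigr\|_{q/2}^{1/2}
    \le\bigl(\sqrt{q-1}\,\|X\|_q\bigr)^d=N^{o(1)}.
  \]
  Likewise $\|r\|_q\le(p/N)\|X\|_{2q}^{2d}=N^{o(1)}$. Markov's inequality proves
  the first two claims, and the factor $N^2$ does not affect them. The sign
  changes act on different coordinates $x_I$ by different characters, so a
  commuting matrix is diagonal. The permutations act transitively on the
  coordinates, so it is scalar.
\end{proof}

Put $\theta=\X/|\X|$. Then $u$ is a function of $\theta$, and $r$ is
$|\X|^{2d}$ times a function of $\theta$. In polar coordinates one sees that,
given $\theta$, the variable $\log r$ has a density $f_\theta$ with
\begin{equation}
  (\log f_\theta)'=-\sigma(\X),\qquad
  \sigma(\X)=\frac1{2d}\sum_{i=1}^n\bigl(X_iV'(X_i)-1\bigr).
  \label{eq:score}
\end{equation}
Let $f=\E f_\theta$ be the density of $\log r$.

\begin{lemma}
  \label{lem:gronwall}
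  For every $K$ there are a number $B=O(\log N/\ell)$ and an invariant function
  $\eps_\theta\ge0$ with $\E\eps_\theta\le N^{-K}$ such that
  \[
    f_\theta(t')\le e^{B|t-t'|}\bigl(f_\theta(t)+\eps_\theta\bigr),\qquad
    f(t')\le e^{B|t-t'|}\bigl(f(t)+N^{-K}\bigr)
    \qquad(t,t'\in\R).
  \]
\end{lemma}

\begin{proof}
  The summands in \eqref{eq:score} are centered, by integration by parts, and
  sub-exponential, by \eqref{eq:base}. Take $B=C_K\sqrt{n\log N}/d$ and
  $\eps_\theta=\E[|\sigma|\1_{\{|\sigma|>B\}}\mid\theta]$. Since $\log N=o(n)$,
  Bernstein's inequality gives $\E\eps_\theta\le N^{-K}$ for large $C_K$. By
  \eqref{eq:score}, $|f_\theta'|$ is at most $Bf_\theta$ plus a function of
  integral $\eps_\theta$. Apply Gr\"onwall's inequality, and then average over
  $\theta$.
\end{proof}

\begin{lemma}
  \label{lem:tail}
  If $t/\ell\to\tau\ge0$, then $f(t)=N^{-\tau^2+o(1)}$. If $\tau>0$, then also
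  $\Pp(\log r>t)=N^{-\tau^2+o(1)}$.
\end{lemma}

\begin{proof}
  Let $\tau>0$ and $\varsigma=t/d$. Then $\varsigma\to0$ and
  $n\varsigma^2/(2v)=(\tau^2+o(1))\log N$. Maclaurin's inequality gives
  $r\le(p/N)(|\X|^2/n)^d$. Hence $\log r>t$ forces
  $|\X|^2/n\ge1+(1+o(1))\varsigma$, and Chernoff's bound shows that this has
  probability at most $N^{-\tau^2+o(1)}$.

  For the lower bound fix $\eps>0$, and let $Q$ be the product law in which each
  coordinate is tilted by $e^{hX^2}$, with $h=(1+\eps)\varsigma/v$. Then
  $\E_QX^2=1+(1+\eps+o(1))\varsigma$, so that $\log\E_Qr=(1+\eps+o(1))t$.
  Moreover $\E_Qr^2\le C^d(\E_Qr)^2$. By the Paley--Zygmund inequality the event
  $\mathcal A=\{\log r>t\}$ has $Q(\mathcal A)\ge N^{-o(1)}$. For fixed $q>1$,
  \[
    \log\Bigl\|\frac{\mathrm dQ}{\mathrm d\Pp}\Bigr\|_q^q
    =(1+o(1))\,q(q-1)\frac{nh^2v}2.
  \]
  H\"older's inequality therefore gives
  \[
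    \Pp(\mathcal A)\ge Q(\mathcal A)^{q/(q-1)}
    \Bigl\|\frac{\mathrm dQ}{\mathrm d\Pp}\Bigr\|_q^{-q/(q-1)}
    \ge N^{-q(1+\eps)^2\tau^2-o(1)}.
  \]
  Let $q\downarrow1$ and $\eps\downarrow0$.

  It follows that $[t,t+\eps\ell]$ has probability $N^{-\tau^2+o(1)}$. Its length
  is $N^{o(1)}$, and by Lemma~\ref{lem:gronwall} the density varies on it by a
  factor $N^{O(\eps)}$. This proves the claim for $f$ when $\tau>0$. For
  $\tau=0$, compare $f(t)$ with $f(\eps\ell)$ in the same way.
\end{proof}

\begin{lemma}
  \label{lem:typical}
  We have $\E|\log r|=O(1+d^2/n)$.
\end{lemma}

\begin{proof}
  Let $b=\lfloor n/d\rfloor$. The variable $R=|x|^2/p$ is the average, over all
  choices of $d$ disjoint blocks of size $b$ in $[n]$, of the product of the
  block means of the $X_i^2$. By Jensen's inequality,
  $\E\log R\ge d\,\E\log\bar Y$, where $\bar Y=b^{-1}\sum_{i\le b}X_i^2$. On
  $\{\bar Y\ge1/2\}$ we have $\log\bar Y\ge(\bar Y-1)-C(\bar Y-1)^2$. The
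  complement has probability exponentially small in $b$, and there we use
  $\log\bar Y\ge b^{-1}\sum_{i\le b}\log X_i^2$, which is bounded in $L^2$. Thus
  $\E\log\bar Y\ge-C/b$. Finally $\E(\log R)_+\le\E R=1$.
\end{proof}

\section{Resolvent analysis and the flow principle}
\label{sec:flow}

The first lemma is useful only far above the eigenvalue spacing, or away from
the spectrum. It will provide the initial condition in Theorem~\ref{thm:flow}.

\begin{lemma}
  \label{lem:concentration}
  Let $A=\sum_ay_ay_a^\T$, with at most $N$ independent samples having
  admissible laws, and let $z$ be at distance at least $N^{-10}$ from
  $[0,\infty)$. Put $G=(A-z)^{-1}$ and $G^{(a)}=(A-y_ay_a^\T-z)^{-1}$. If these
  matrices have norm at most $\Lambda\ge1$ with overwhelming probability, then
  \[
    e^\T Ge-p^{-1}\E\Tr G\prec\Lambda^3N^{-1/2}.
  \]
\end{lemma}

\begin{proof}
  By Lemma~\ref{lem:marginals}, $\E G$ is scalar. The Sherman--Morrison formula
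  and the independence of $y_a$ and $G^{(a)}$ give
  \[
    e^\T G^{(a)}e-e^\T Ge=(e^\T G^{(a)}y_a)^2(1-y_a^\T Gy_a)\prec\Lambda^3/N.
  \]
  The left side is at most $2N^{10}$, so the bound holds in every $L^q$, up to a
  factor $N^{o(1)}$. It therefore holds for the increments of the Doob
  martingale of $e^\T Ge$. Apply Burkholder's inequality.
\end{proof}

\begin{lemma}
  \label{lem:eigenvector}
  Let $z=E+i\eta$ with $|E_k-E|\le\eta$ and $E_k>0$, and put
  $\xi_a=u_a^\T(S-y_ay_a^\T-z)^{-1}u_a$. Then
  \[
    \psi_k(a)^2\le\frac{2\eta}{E_k}\,\frac{D_a\Imc\xi_a}{|D_a+\xi_a|^2}
    \le\frac{4\eta}{E_k}\,\frac{|\xi_a|}{\Imc\xi_a}.
  \]
\end{lemma}

\begin{proof}
  The spectral theorem gives
  $\langle u_a,\phi_k\rangle^2\le2\eta\Imc u_a^\T(S-z)^{-1}u_a$, and
  $u_a^\T(S-z)^{-1}u_a=D_a\xi_a/(D_a+\xi_a)$. This is the first inequality. For
  the second, use $D_a\le|D_a+\xi_a|+|\xi_a|$ and $|D_a+\xi_a|\ge\Imc\xi_a$.
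\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
  Put $z_j=z-(m-j)\beta/p$ and $\eta_j=\Imc z_j=\eta+(m-j)|\Imc\beta|/p$. The
  hypotheses give
  \begin{equation}
    \sum_{j=1}^m\frac1{p\eta_j}\le N^{o(1)},\qquad
    \frac{|\beta|+|\beta|^2}{p\eta}\le N^{-\delta+o(1)}\Theta^2.
    \label{eq:sum-eta}
  \end{equation}

  \emph{A modified process.} We reject a sample if the estimate has already
  failed in its direction. Starting from $A_0$, define recursively
  \begin{gather*}
    G_j=(A_j-z_j)^{-1},\qquad
    \mathcal U_j=\bigl\{e:\ |e^\T G_ie-\xi_0|\le\Theta\Gamma/2
    \text{ for all }i\le j\bigr\},\\
    A_j=A_{j-1}+\1_{\{u_j\in\mathcal U_{j-1}\}}D_j^{-1}u_ju_j^\T.
  \end{gather*}
  Let $\mathcal F_j$ be generated by $A_0$ and the first $j$ samples, and let
  $\nu$ be the law of $u$. Fix $K\ge5$ and define the stopping times
  \[
    J=\min\{j:\nu(\mathcal U_j^c)>N^{-K}\},\qquad
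    J_e=\min\{j:e\notin\mathcal U_j\}.
  \]

  Put $H_j=(A_{j-1}-z_j)^{-1}$, so that $H_j-G_{j-1}=(\beta/p)G_{j-1}H_j$. For
  $e\in\mathcal U_{j-1}$ we have
  $|G_{j-1}e|^2=\Imc(e^\T G_{j-1}e)/\eta_{j-1}\le2\Gamma/\eta_j$. By
  \eqref{eq:sum-eta} it follows that
  \begin{equation}
    |H_je|^2\le\frac{8\Gamma}{\eta_j},\qquad
    |e^\T H_je-\xi_0|\le\Theta\Gamma
    \qquad(e\in\mathcal U_{j-1}).
    \label{eq:H}
  \end{equation}
  Fix $e$, let $1\le j\le J\wedge J_e\wedge m$, and write $w=H_je$. The
  Sherman--Morrison formula gives
  \begin{equation}
    e^\T G_je-e^\T G_{j-1}e
    =\frac\beta p\,w^\T w-\frac{\beta^2}{p^2}\,w^\T G_{j-1}w-Y_j,
    \label{eq:increment}
  \end{equation}
  where
  \[
    Y_j=\1_{\{u_j\in\mathcal U_{j-1}\}}\frac{(w^\T u_j)^2}{D_j+u_j^\T H_ju_j}.
  \]

  \emph{The drift.} Integrating first over $D_j$, we get
  \[
    \E[Y_j\mid\mathcal F_{j-1}]
    =\int_{\mathcal U_{j-1}}(w^\T u)^2\,\Phi_u(u^\T H_ju)\,\nu(\mathrm du),
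  \]
  whereas (a) gives
  $\int(w^\T u)^2\Phi_u(\zeta)\,\nu(\mathrm du)=(\beta/p)w^\T w$. Apply
  \eqref{eq:H} to $u$ and use (c). On $\mathcal U_{j-1}^c$ use
  $|\Phi_u(\zeta)|\le N$. The two integrals then differ by at most
  \[
    \frac{|w|^2}pN^{-\delta}\Theta+N^{1-K}|w|^2
    \le\frac{C\Gamma}{p\eta_j}N^{-\delta}\Theta.
  \]
  The second term in \eqref{eq:increment} is at most
  $|\beta|^2|w|^2/(p^2\eta)$ in modulus. By \eqref{eq:sum-eta} and \eqref{eq:H},
  the moduli of the conditional means of the increments sum to at most
  $N^{-\delta+o(1)}\Theta\Gamma$.

  \emph{The martingale.} Fix $q\ge2$. When $u_j\in\mathcal U_{j-1}$, the
  denominator of $Y_j$ has imaginary part at least $\Gamma/2$. Hence (a), (c)
  and \eqref{eq:H} give
  \[
    \E[|Y_j|^q\mid\mathcal F_{j-1}]
    \le N^{o(1)}\Bigl(\frac\Gamma{p\eta_j}\Bigr)^q\Gamma^{1-q}.
  \]
  By \eqref{eq:sum-eta}, the sum over $j$ is at most
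  $N^{o(1)}\Gamma^q(p\eta\Gamma)^{1-q}$. Since $p\eta\Gamma\ge1$, the
  Burkholder--Rosenthal inequality~\cite[Theorem~21.1]{Burkholder} bounds the
  $L^q$ norm of the maximum of the stopped martingale by
  \[
    N^{o(1)}\Gamma(p\eta\Gamma)^{-1/2}\le N^{-\delta/2+o(1)}\Theta\Gamma.
  \]
  Together with (d) and the drift bound, this shows that for every $K'$ and all
  large $n$,
  \begin{equation}
    \sup_e\Pp(J_e\le J\wedge m)\le N^{-K'}.
    \label{eq:stop}
  \end{equation}

  \emph{Removing the modification.} Integrating \eqref{eq:stop} against $\nu$
  gives $\E\nu(\mathcal U_{J\wedge m}^c)\le N^{-K'}$. Take $K'=2K$. By Markov's
  inequality, $\Pp(J\le m)\le N^{-K}$. The probability that a sample is rejected
  at some step $j\le J\wedge m$ is at most $mN^{-K}$. Outside an event of
  probability $3N^{1-K}$ we therefore have $A_m=A$ and $e\in\mathcal U_m$. Since
  $K$ was arbitrary, the theorem follows.
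\end{proof}

\section{The tail of the spectrum}
\label{sec:tail}

\subsection{Long and short samples}

Let $E$ be deterministic, with $\ell^{-1}\log E\to\tau>0$, and put $L=\log^2N$.
By \eqref{eq:scales}, $E=N^{o(1)}$, $E$ exceeds every power of $\log N$, and
$\log L=o(\ell)$. Call a sample \emph{long} if $r>E/L$ and \emph{short}
otherwise. Let $T$ be the set of indices of the long samples, $m=|T|$, and
$A_0=\sum_{a\notin T}y_ay_a^\T$.

\begin{lemma}
  \label{lem:count}
  Given $T$, with overwhelming probability $\|A_0\|\le E/\sqrt{\log N}$. If
  $\tau<1$, then with overwhelming probability both $m$ and the number of
  eigenvalues of $S$ above $E$ equal $N^{1-\tau^2+o(1)}$. If $\tau>1$, then
  $\Pp(E_1>E)\to0$.
\end{lemma}

\begin{proof}
  Given $T$, the matrix $A_0$ has mean of norm at most $2$ and independent
  summands of norm at most $E/L$. The matrix Chernoff bound~\cite{Tropp} gives
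  $\Pp(\|A_0\|\ge t\mid T)\le p(2\mathrm e/t)^{tL/E}$ for $t\ge2\mathrm e$. Take
  $t=E/\sqrt{\log N}$.

  The variable $m$ is binomial, with mean $N^{1-\tau^2+o(1)}$ by
  Lemma~\ref{lem:tail}. When $\|A_0\|\le E$, at most $m$ eigenvalues exceed $E$.
  This proves the upper bounds.

  For the lower bound, let the columns of $U$ be the directions of the
  $m'=N^{1-\tau^2+o(1)}$ samples with $r>2E$. By Lemma~\ref{lem:marginals}, the
  off-diagonal entries of $U^\T U$ are $\prec N^{-1/2}$, so
  $\Tr(U^\T U-I)^2\prec m'^2/N$. Hence all but $o(m')$ eigenvalues of $U^\T U$
  exceed $1/2$. Since $S\succeq2E\,UU^\T$, the claim follows.
\end{proof}

From now on $\tau<1$. Call a direction $\theta$ \emph{regular} if the point of
the ray $\R_+\theta$ at which $r=E/L$ satisfies $|\X|^2\le2n$. A long sample
with an irregular direction has $|\X|^2>2n$, an event of probability
exponentially small in $n$. So with overwhelming probability there is none. We
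condition on this and on $T$. The samples are then independent, and the long and
the short ones each have a common admissible law.

We also divide all samples by $\sqrt E$. Thus $S$ is replaced by $S/E$, and
$D=E/r$. The vectors $\psi_k$ are unchanged, $\|A_0\|\le(\log N)^{-1/2}$ with
overwhelming probability, and long samples satisfy
$\langle e,u\rangle^2\prec N^{-1}$. Define
\[
  g(w)=\E\bigl[p^{-1}\Tr(A_0-w)^{-1}\,\big|\,\|A_0\|\le(\log N)^{-1/2}\bigr].
\]
This is the Stieltjes transform of a probability measure on $[0,o(1)]$. Hence,
uniformly for $\Rec w\ge1/2$,
\begin{equation}
  g(w)=-\frac{1+o(1)}w,\qquad g'(w)=\frac{1+o(1)}{w^2},\qquad
  \Imc g(w)=(1+o(1))\frac{\Imc w}{|w|^2}.
  \label{eq:g}
\end{equation}
Lemma~\ref{lem:concentration}, with $\Lambda=4$, gives for such $w$
\begin{equation}
  e^\T(A_0-w)^{-1}e-g(w)\prec N^{-1/2}.
  \label{eq:short}
\end{equation}
For $w$ on or very near the real axis, first move it by $O(N^{-10})$.

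\begin{lemma}
  \label{lem:smooth}
  For a long sample, the conditional density of $D$ given $u$ is at most
  $N^{o(1)}$ on $[1/4,4]$. If $|\xi+1|\le1/4$ and $\Imc\xi\ge N^{-1}$, then
  \[
    |\Phi_u(\xi)|+|\Phi_u'(\xi)|\le N^{o(1)},\qquad
    \E\bigl[|D+\xi|^{-2}\,\big|\,u\bigr]\le\frac{N^{o(1)}}{\Imc\xi},\qquad
    -\Imc\E\Phi_u(\xi)\ge N^{-o(1)}.
  \]
\end{lemma}

\begin{proof}
  For regular $\theta$, the part of the ray on which $1/8\le D\le L$ lies in
  $\{|\X|^2\le3n\}$. There $|\sigma|\le Cn$. By \eqref{eq:score}, the conditional
  density of $D$ given $\theta$ has logarithmic derivative $O(n)$ on $[1/8,8]$.
  As it integrates to at most one, this density and its derivative are $O(n^2)$
  on $[1/4,4]$. The bounds on $\Phi_u$ and on $\E[|D+\xi|^{-2}\mid u]$ follow by
  integration, and the bound on $\Phi_u'$ by one integration by parts on
  $[1/4,4]$. Outside that interval $|D+\xi|\ge1/2$. Bounds given $\theta$ imply
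  bounds given $u$.

  By Lemma~\ref{lem:tail}, $D$ falls in an interval $I\subset[1/4,4]$ of length
  at least $N^{-1}$ with probability at least $N^{-o(1)}|I|$. The irregular
  directions make a negligible difference. Therefore
  \[
    -\Imc\E\Phi_u(\xi)=\E\frac{\Imc\xi}{|D+\xi|^2}
    \ge\frac{\Pp(|D+\Rec\xi|\le\Imc\xi)}{2\Imc\xi}\ge N^{-o(1)}.\qedhere
  \]
\end{proof}

\subsection{The localized phase}

\begin{proposition}
  \label{prop:localized}
  The conclusions of Theorem~\ref{thm:main}\textup{(ii)} hold.
\end{proposition}

\begin{proof}
  Choose $\kappa'\in(\kappa,1/2)$, and use the construction above with
  $\tau=\sqrt{1-\kappa'}$. Put $\eps=(1/2-\kappa')/4$ and $h=N^{-1/2+2\eps}$. All
  statements in this proof hold with probability tending to one. Write
  $D_{(j)}=E/r_{(j)}$. By Lemma~\ref{lem:tail}, $D_{(1)}\ge e^{-2\ell}$ and
  $D_{(k)}\le1$.

  \emph{Spacing of the lengths.} Let $F$ be the distribution function of $E/r$
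  before any conditioning. By Lemma~\ref{lem:tail}, it is Lipschitz on
  $[e^{-2\ell},L]$ with constant $N^{\kappa'-1+o(1)}$. The variables
  $F(D_{(j)})$ are uniform order statistics. Representing them by partial sums of
  exponential variables shows that
  $|F(D_{(j)})-F(D_{(k)})|\ge|j-k|N^{-1-\eps/2}$ for all $j$. Hence
  \begin{equation}
    |D_{(j)}-D_{(k)}|\ge|j-k|N^{-1/2+3\eps}\qquad(j\le m).
    \label{eq:spacing}
  \end{equation}

  \emph{Reduction to the long samples.} Let $U$ have columns $u_a$, $a\in T$.
  For $t\in[1/2,N]$ put
  \[
    M(t)=\diag(D_a)+U^\T(A_0-t)^{-1}U=\diag(D_a+g(t))+\mathcal E(t).
  \]
  All entries of $\mathcal E(t)$ are at most $N^{-1/2+\eps}$ in modulus. On the
  diagonal this is \eqref{eq:short}, and off the diagonal it is
  Lemma~\ref{lem:marginals}. A grid makes the bound simultaneous in $t$. In
  \[
    \begin{pmatrix}A_0-t&U\\U^\T&-\diag(D_a)\end{pmatrix}
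  \]
  both diagonal blocks are negative definite, and the Schur complements are
  $S/E-t$ and $-M(t)$. So the number of eigenvalues of $S/E$ above $t$ is the
  number of negative eigenvalues of $M(t)$.

  If $|D_{(k)}+g(t)|\le h$, then \eqref{eq:spacing} gives
  \begin{equation}
    N^{-1/2+\eps}\sum_{a\in T\setminus\{a_k\}}\frac1{|D_a+g(t)|}\le N^{-\eps}.
    \label{eq:nonresonant}
  \end{equation}
  Define $t_-<t_+$ by $-g(t_\pm)=D_{(k)}\mp h$. At these two points, the matrix
  with entries $\mathcal E_{ab}|D_a+g|^{-1/2}|D_b+g|^{-1/2}$ has
  Hilbert--Schmidt norm at most $2N^{-\eps}$. Thus $M(t_\pm)$ has the inertia of
  $\diag(D_a+g(t_\pm))$, which has $k-1$ negative entries at $t_+$ and $k$ at
  $t_-$. Consequently $t=E_k/E$ satisfies
  \begin{equation}
    |D_{(k)}+g(t)|\le h.
    \label{eq:location}
  \end{equation}
  By \eqref{eq:g}, $E_k/r_{(k)}\to1$.

  \emph{The eigenvector.} Put $\varphi_a=\langle u_a,\phi_k\rangle/D_a$ for
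  $a\in T$. The eigenvalue equation gives $\varphi\ne0$ and $M(t)\varphi=0$. Hence
  \[
    |D_a+g(t)|\,|\varphi_a|\le N^{-1/2+\eps}\|\varphi\|_1,
  \]
  and \eqref{eq:nonresonant} shows that
  $\sum_{a\ne a_k}|\varphi_a|\le N^{-\eps}\|\varphi\|_1$. Now
  $\psi_k(a)=\varphi_a\sqrt{D_a/t}$ and $D_a=N^{o(1)}$ on $T$. So the long
  samples other than $a_k$ carry mass $o(1)$. The short samples carry mass
  $\phi_k^\T A_0\phi_k/t=o(1)$.

  \emph{The gaps.} Apply \eqref{eq:spacing} and \eqref{eq:location} to finitely
  many consecutive indices $j\ge k$. The error $h$ is negligible compared with
  the gaps, and $(-1/g)'=1+o(1)$. Therefore
  \[
    E_j-E_{j+1}=(1+o(1))(r_{(j)}-r_{(j+1)}).
  \]
  Let $\kappa>0$, and define $t_k$ by $\Pp(\log r>t_k)=k/N$. By
  Lemmas~\ref{lem:gronwall} and~\ref{lem:tail}, $f=(1+o(1))f(t_k)$ on the
  interval of radius $N^{-\kappa/4}$ about $t_k$. Each half of this interval has
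  probability $N^{3\kappa/4-1+o(1)}\gg\sqrt k/N$, so the interval contains the
  variables $\log r_{(j)}$ in question. Consecutive uniform spacings, multiplied
  by $N$, converge to independent exponentials. The claim follows with
  $\Delta_n=e^{t_k}/(Nf(t_k))$.
\end{proof}

\subsection{The fractal phase}

\begin{proposition}
  \label{prop:fractal}
  Suppose that $\kappa=1-\tau^2\in[1/2,1)$ and $0<\eps<(1-\kappa)/4$, and put
  $\eta=N^{-\kappa+\eps}$. With overwhelming probability there is a set $W$ with
  $|W|\le N^{2\kappa-1+3\eps+o(1)}$ such that, whenever $|E_k/E-1|\le\eta$,
  \[
    \|\psi_k\|_\infty^2\le N^{1-2\kappa+\eps+o(1)},\qquad
    \sum_{a\notin W}\psi_k(a)^2=o(1).
  \]
\end{proposition}

\begin{proof}
  We apply Theorem~\ref{thm:flow} to the short matrix $A_0$ and the $m$ long
  samples. Put $\gamma=m/p=N^{\kappa-1+o(1)}$ and
  \[
    z=1+i\eta,\qquad \zeta=g(1)+i(\eta+\gamma),\qquad
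    \xi_0=g(z-\gamma\beta),\qquad \Theta=\tfrac12.
  \]
  Condition (a) is Lemma~\ref{lem:marginals}, and (b) is Lemma~\ref{lem:smooth}.
  By (b) and \eqref{eq:g}, $\Gamma=N^{o(1)}(\eta+\gamma)$. Since $\kappa\ge1/2$,
  \[
    N^{\kappa-1-o(1)}\le\Gamma\le N^{\kappa-1+\eps+o(1)},\qquad
    \Gamma\ge N^{-o(1)}\sqrt{\eta\gamma}=N^{-1/2+\eps/2-o(1)}.
  \]
  The first lower bound gives $p\eta\Gamma\ge N^{\eps-o(1)}$. The second, with
  \eqref{eq:short}, gives (d). Finally $|\xi_0-\zeta|\le N^{o(1)}\Gamma$ and
  $\Gamma\le N^{-2\eps}$, so Lemma~\ref{lem:smooth} gives (c) with
  $\delta=\eps/2$. We conclude that, with overwhelming probability,
  \[
    |e^\T(S/E-z)^{-1}e-\xi_0|\le\Gamma/4.
  \]

  The same argument applies when sample $a$ is removed, and we may then take
  $e=u_a$. The resulting point $\xi_0$ depends only on whether $a$ is long or
  short, and in both cases it obeys the estimates above. Apply
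  Lemma~\ref{lem:eigenvector} to $S/E$. Its second inequality gives
  \[
    \psi_k(a)^2\le C\eta/\Gamma\le N^{1-2\kappa+\eps+o(1)}\qquad(1\le a\le N).
  \]

  Now let $\xi_0$ be the point obtained when a long sample is removed, and set
  \[
    \omega=N^{\kappa-1+3\eps},\qquad W=\{a\in T:|D_a+\Rec\xi_0|\le\omega\}.
  \]
  By Lemma~\ref{lem:smooth} and Chernoff's bound, with overwhelming probability
  \[
    \#\{a\in T:|D_a+\Rec\xi_0|\le t\}\le N^{o(1)}mt\qquad(\omega\le t\le1/4).
  \]
  This bounds $|W|$. Since $\omega\gg\Gamma$, the first inequality of
  Lemma~\ref{lem:eigenvector} and a dyadic sum give
  \[
    \sum_{a\in T\setminus W}\psi_k(a)^2
    \le C\eta\Gamma\sum_{a\in T\setminus W}\frac{D_a}{|D_a+\Rec\xi_0|^2}
    \le N^{o(1)}\frac{\eta\Gamma m}\omega\le N^{-\eps+o(1)}.
  \]
  The short samples carry mass at most $2\|A_0\|=o(1)$.
\end{proof}

\section{The bulk}
\label{sec:bulk}

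We return to the original normalization. For a number $N'$ and a law $\mu'$ of
the samples, put
\[
  \Psi_{N',\mu'}(\xi)=\frac{N'}p\,\E_{\mu'}\frac r{1+r\xi}-\frac1\xi.
\]
For $z\in\C_+$ the equation $\Psi_{N',\mu'}(\xi)=z$ has exactly one solution in
$\C_+$, and as a function of $z$ this solution is the Stieltjes transform of a
probability measure~\cite{SB}. Let $s_n(z)$ be the solution for $(N,\mu)$. At
the critical scale it converges to the transform found in~\cite{Xie}.

\begin{proposition}[Local law]
  \label{prop:bulk}
  Fix $\eps>0$. Let $z=E+i\eta$ with $|\log E|=o(\ell)$ and
  $N^{-1+\eps}\le\eta\le N^{-\eps}$. Suppose that $E\ge1+\eps$ or that $c>1$.
  Then $|s_n(z)|\asymp1/E$ and $\Imc s_n(z)\ge N^{-o(1)}$. There is
  $\delta_0>0$, depending only on $\eps$, such that with overwhelming probability
  \[
    |e^\T(S-z)^{-1}e-s_n(z)|\le N^{-\delta_0}\Imc s_n(z).
  \]
  The same holds with one sample removed, if $s_n$ is defined from $(N-1,\mu)$.
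\end{proposition}

\begin{proof}
  We write the proof for $N$ samples; it is identical for $N-1$. Put
  $\zeta=s_n(z)=-\zeta_1+i\zeta_2$.

  \emph{The position of $\zeta$.} The imaginary and real parts of the equation
  give
  \begin{equation}
    \frac Np\,\E\Bigl|\frac{r\zeta}{1+r\zeta}\Bigr|^2<1,\qquad
    E=\frac Np\,\E\frac r{|1+r\zeta|^2}+\eta\,\frac{\zeta_1}{\zeta_2}.
    \label{eq:parts}
  \end{equation}
  Also $1+z\zeta=(N/p)\E[r\zeta/(1+r\zeta)]$, so $|1+z\zeta|\le\sqrt{N/p}$. We
  claim that
  \begin{equation}
    \zeta_1\asymp|\zeta|\asymp1/E.
    \label{eq:sector}
  \end{equation}
  For $c>1$ this is immediate, because $z\zeta$ lies in a disc about $-1$ whose
  radius stays below one.

  Suppose instead that $E\ge1+\eps$. We have $|\zeta|\le C/E$. Splitting
  according to whether $r|\zeta|\le1/2$, and using \eqref{eq:parts} and
  $\E r=p/N$, gives $|1+z\zeta|\le C\sqrt{|\zeta|}$. Hence $|\zeta|\asymp1/E$. If
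  $\zeta_1\le\vartheta|\zeta|$ with $\vartheta\in(0,1)$, then
  $|1+r\zeta|^2\ge1-\vartheta^2$ for all $r$, and \eqref{eq:parts} gives
  $E\le(1-\vartheta^2)^{-1}+o(1)$. This is false for small fixed $\vartheta$,
  which proves \eqref{eq:sector}.

  By Lemma~\ref{lem:tail}, the density of $D$ on $[\zeta_1/2,2\zeta_1]$ is at
  least $N^{-o(1)}$. If $\zeta_2\le\zeta_1/2$, restrict the first expectation in
  \eqref{eq:parts} to $\{|D-\zeta_1|\le\zeta_2\}$. This gives
  $1\ge N^{-o(1)}/\zeta_2$. In either case $\zeta_2\ge N^{-o(1)}$.

  \emph{A length distribution with no linear response.} Put
  $t_0=\min(\zeta_1,\zeta_2)/2$, and let $\pi$ be the uniform law on the union of
  the two intervals
  \[
    \{\zeta_1-t:\ t_0/2\le t\le t_0\},\qquad
    \{\zeta_1+\zeta_2^2/t:\ t_0/2\le t\le t_0\}.
  \]
  It is supported where $D\asymp1/E$, and its density is $N^{o(1)}$. Put
  $\Phi(\xi)=\int(D+\xi)^{-1}\pi(\mathrm dD)$. The expression
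  \[
    \frac1{-t+i\zeta_2}+\frac1{\zeta_2^2/t+i\zeta_2}=-\frac i{\zeta_2}
  \]
  does not depend on $t$. Evaluating $\int(D+\zeta)^{-2}\dd D$ at the four
  endpoints therefore gives $\Phi'(\zeta)=0$, and so
  \begin{equation}
    |\Phi(\xi)-\Phi(\zeta)|\le N^{o(1)}|\xi-\zeta|^2
    \qquad(|\xi-\zeta|\le\zeta_2/2).
    \label{eq:quadratic}
  \end{equation}
  Moreover $\beta=\Phi(\zeta)$ satisfies condition (b) of
  Theorem~\ref{thm:flow}.

  \emph{The subsample.} Apply Lemma~\ref{lem:gronwall} with $K=10$, and note that
  $e^B=N^{o(1)}$ and $f_\theta\le e^B(1+\eps_\theta)$. The invariant set
  \[
    \Omega=\{\theta:\ f_\theta(\log E)\ge f(\log E)/2,\ \eps_\theta\le N^{-5}\}
  \]
  satisfies
  \[
    2e^B\Pp(\Omega)\ge\E[f_\theta(\log E)\1_\Omega]
    \ge\tfrac12f(\log E)-2e^BN^{-5}.
  \]
  Thus $\Pp(\Omega)\ge N^{-o(1)}$. For $\theta\in\Omega$,
  Lemma~\ref{lem:gronwall} gives $f_\theta\ge N^{-o(1)}$ within any bounded
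  distance of $\log E$. Let $\mu''$ be the law of a sample whose direction
  $\theta$ is conditioned on $\Omega$ and for which $D$ is independent of
  $\theta$, with law $\pi$. Then $\mu''$ is invariant and
  $\mu''\le N^{o(1)}\mu$.

  Put $\delta_0=\min(\eps/3,1/20)$ and $\alpha=N^{-\delta_0}$. We can write
  \[
    \mu=(1-\alpha)\mu'+\alpha\mu''
  \]
  with $\mu'\le2\mu$ admissible. Generate each sample from this mixture, and
  condition on the set of samples drawn from $\mu''$. With overwhelming
  probability its size $m$ satisfies $|m-\alpha N|\le\sqrt N$. Let $A_0$ be the
  contribution of the other samples to $S$.

  We apply Theorem~\ref{thm:flow} with $\xi_0=\zeta$, $\Theta=\alpha$ and
  $\delta=\delta_0/2$. Here $\Phi_u=\Phi$ and $\Gamma=\zeta_2=N^{o(1)}$.
  Condition (a) is Lemma~\ref{lem:marginals}, (c) follows from
  \eqref{eq:quadratic}, and $p\eta\Gamma\Theta^2\ge N^{\delta_0-o(1)}$. Only (d)
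  remains.

  \emph{The initial condition.} The point $z_0=z-m\beta/p$ has
  $|z_0|\le N^{o(1)}$ and $\Imc z_0\ge\alpha N^{-o(1)}$. Put
  $\bar s=p^{-1}\E\Tr(A_0-z_0)^{-1}$ and $\Psi=\Psi_{N-m,\mu'}$. By
  Lemma~\ref{lem:concentration},
  \begin{equation}
    e^\T(A_0-z_0)^{-1}e-\bar s\prec\alpha^{-3}N^{-1/2}.
    \label{eq:initial}
  \end{equation}
  We show that $\bar s$ and $\zeta$ both nearly solve $\Psi(\xi)=z_0$. For
  $\zeta$, the mixture decomposition and $\Psi_{N,\mu}(\zeta)=z$ give
  \[
    |\Psi(\zeta)-z_0|\le N^{-1/2+o(1)}.
  \]
  For $\bar s$, the Sherman--Morrison formula gives
  \[
    1+z_0\bar s=\frac{N-m}p\,\E\frac{r\xi}{1+r\xi},\qquad
    \xi=u^\T(A_0-yy^\T-z_0)^{-1}u,
  \]
  where $y$ is one of the samples in $A_0$. Removing a sample changes $\bar s$ by
  $O(1/(p\Imc z_0))$, so $\xi-\bar s$ also obeys the bound \eqref{eq:initial}.
  Both $\xi$ and $\bar s$ are values at $z_0$ of Stieltjes transforms of measures
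  on $[0,\infty)$. Hence $|1+r\xi|$ and $|1+r\bar s|$ are at least
  $\Imc z_0/|z_0|$; see~\cite[Lemma~6.1]{Xie}. Since $p^{-1}\E\Tr A_0\le2$, we
  also have $|\bar s|\ge\Imc\bar s\ge\alpha N^{-o(1)}$. Replacing $\xi$ by
  $\bar s$ and dividing by $\bar s$, we obtain
  \[
    |\Psi(\bar s)-z_0|\le\alpha^{-6}N^{-1/2+o(1)}.
  \]

  Both errors are $o(\Imc z_0)$. By uniqueness, $\zeta$ and $\bar s$ are the
  values of one Stieltjes transform at the points $\Psi(\zeta)$ and
  $\Psi(\bar s)$ of $\C_+$. Near $z_0$ its derivative is at most
  $4(\Imc z_0)^{-2}$. Thus
  \[
    |\bar s-\zeta|\le\alpha^{-8}N^{-1/2+o(1)}\le\alpha^2N^{o(1)}.
  \]
  With \eqref{eq:initial} this proves (d), and Theorem~\ref{thm:flow} gives the
  proposition.
\end{proof}

\begin{lemma}
  \label{lem:bottom}
  If $c>1$, there is a deterministic $E\le1$ with $|\log E|=o(\ell)$ such that
  $\E\#\{j\le N:E_j<E\}=o(N)$.
\end{lemma}

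\begin{proof}
  Take $\log E=-\sqrt{\ell(1+d^2/n)}$. By Lemma~\ref{lem:typical} and
  \eqref{eq:scales}, $r/E\to\infty$ in probability. We have
  \[
    \E\sum_{j\le N}\frac{E_j}{E_j+E}=N\,\E\frac{r_1\xi}{1+r_1\xi},\qquad
    \xi=u_1^\T(S-y_1y_1^\T+E)^{-1}u_1.
  \]
  The matrix $S-y_1y_1^\T$ has at least $p-N$ zero eigenvalues. By
  Lemma~\ref{lem:concentration}, $\xi\ge(1-1/c)/(2E)$ with overwhelming
  probability. The expectation on the left is therefore $N-o(N)$. Each of its
  terms is at most one, and is at most $1/2$ when $E_j<E$.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Part (i) follows from Lemma~\ref{lem:count}, applied with $\tau$ slightly above
  and slightly below $\sqrt{1-\kappa}$. Part (ii) is
  Proposition~\ref{prop:localized}.

  For (iii), part (i) places $E_k$, with probability tending to one, in a
  deterministic interval on which $\ell^{-1}\log E=\sqrt{1-\kappa}+o(1)$. Cover
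  this interval by a grid of relative spacing $N^{-1}$, which has at most $N^2$
  points. Apply Proposition~\ref{prop:fractal} at every grid point, with a
  sufficiently small value of its parameter $\eps$.

  For (iv), we may assume that $\eps<1$. Lemma~\ref{lem:count} shows that
  $\log E_k\le o(\ell)$ with probability tending to one. If $c>1$ and
  $k\le(1-\eps)N$, Lemma~\ref{lem:bottom} shows that also
  $\log E_k\ge-o(\ell)$. In both cases of the statement, $E_k$ is therefore
  within $\eta=N^{-1+\eps/2}$ of a point $E$ in a deterministic grid of
  polynomial size, all of whose points satisfy the hypotheses of
  Proposition~\ref{prop:bulk} with $\eps/2$ in place of $\eps$. Apply that
  proposition at every grid point and for every $a$, with sample $a$ removed and
  $e=u_a$. It gives $|\xi_a|/\Imc\xi_a\le N^{o(1)}$. Lemma~\ref{lem:eigenvector}
  then yields $\psi_k(a)^2\le N^{o(1)}\eta$ for all $a$.
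\end{proof}

\section{Two questions}

The analogy with the Rosenzweig--Porter model suggests that the Poisson gaps of
Theorem~\ref{thm:main}(ii) give way to the gaps of the Gaussian orthogonal
ensemble as soon as $\kappa>1/2$. Our local law holds just above the eigenvalue
spacing, but it does not provide the comparison with a Gaussian model that a
proof would need. For $c\le1$ there is a further gap at low energies. There
$\Rec s_n$ can be positive, and then no law of positive lengths satisfies
$\Phi'(\zeta)=0$. Do delocalization and Gaussian statistics hold at all ranks
past $\sqrt N$?

The condition $d^3\gg n\log n$ enters through the logarithmic loss in the matrix
Chernoff bound. The scale $\ell$ of the longest samples becomes of order one
only at $d\asymp(n/\log n)^{1/3}$, and below this degree we expect no localized
eigenvectors. What is the phase diagram at that threshold, where outliers first
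separate from the MP edge?

\end{document}
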